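\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\poi}{\mathrm{poi}}
\newcommand{\Poi}{\mathrm{Poi}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Subharmonic functions, an obstacle problem,\\ and sharp estimation of the unseen}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the estimation of the support size from $n$ independent samples of a distribution whose non-zero masses are at least $1/k$. Wu and Yang found the sample complexity and the logarithm of the minimax risk up to constant factors. We find both up to a factor $1+o(1)$, over the whole range of parameters. The risk is governed by $k^{-\Psi(\alpha)}$, where $\alpha=\frac{n}{k\log k}$ and $\Psi$ is the value of a planar obstacle problem. This problem has the solution $\Psi(\alpha)=\frac4\pi\int_0^{\pi\sqrt\alpha}\sqrt{1-u^2}\,du$ for $\alpha\le\frac1{4+\pi^2}$, and $\Psi(\alpha)=1+\alpha$ for $\alpha\ge\frac13$. For every $n=o(k\log k)$ the risk itself is $(\frac14+o(1))k^{-\Psi(\alpha)}$. In particular, an additive error $\epsilon k$ with $\epsilon=k^{-o(1)}$ bounded away from $\frac12$ requires exactly $(\frac14+o(1))\frac{k}{\log k}\log^2\frac1{2\epsilon}$ samples.
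\end{abstract}

\section{Introduction}

\subsection{Model}

How many species does a population contain, including those that a sample has missed? We consider this question in the model of \cite{RRSS09,WY19}. Let $\calD_k$ be the set of distributions $P$ on $\mathbb N$ whose non-zero masses are at least $1/k$, and let $S=S(P)\le k$ be the support size. From $n$ independent samples of $P$ we form an integer-valued estimator $\hat S$. The \emph{minimax risk} and the \emph{sample complexity} are
\begin{align*}
R^*(k,n)&=\inf_{\hat S}\sup_{P\in\calD_k}\E\Big(\frac{\hat S-S}{k}\Big)^2,\\
n^*(k,\epsilon)&=\min\Big\{n:\ \exists \hat S\ \text{with}\ \sup_{P\in\calD_k}\Prob[|\hat S-S|\ge\epsilon k]\le0.1\Big\}.
\end{align*}
The \emph{fingerprint} $h_j$ is the number of symbols observed exactly $j$ times.

\subsection{Main results}

For $a>0$ and $z\in\C$ let
\[
Q_a(z)=\min_{t\ge a}\frac{|z-t|^2}{2t}.
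\]
The exponent of the risk is the value of the following obstacle problem:
\begin{equation}\label{eq:Psi}
\Psi(\alpha)=2\sup\Big\{V(0):\ V\text{ subharmonic on }\C,\ \ V\le\tfrac12+Q_\alpha,\ \ V\le0\text{ on }[\alpha,\infty)\Big\}.
\end{equation}

\begin{prop}\label{prop:Psi}
The function $\Psi$ is continuous and $\Psi(\alpha)-\alpha$ is nondecreasing. Let $\alpha_1=\frac1{4+\pi^2}\approx0.072$. There is a threshold $\alpha_2\in(\alpha_1,\frac13]$ such that $\Psi(\alpha)=1+\alpha$ if and only if $\alpha\ge\alpha_2$. For $\alpha\le\alpha_1$,
\begin{equation}\label{eq:semi}
\Psi(\alpha)=\frac4\pi\int_0^{\pi\sqrt\alpha}\sqrt{1-u^2}\,du=4\sqrt\alpha-\frac{2\pi^2}3\alpha^{3/2}+O(\alpha^{5/2}).
\end{equation}
\end{prop}

\begin{theorem}\label{thm:main}
Let $\alpha=\frac n{k\log k}$. There are absolute constants $c,C>0$ such that, for $k\ge2$ and $1\le n\le k^2$,
\begin{equation}\label{eq:main}
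c\,k^{-\Psi(\alpha)}\le R^*(k,n)\le C(\log k)^9\,k^{-\Psi(\alpha)}.
\end{equation}
The logarithmic factor can be removed if $\alpha\le\alpha_1$, and also if $\alpha\ge\alpha_2+\delta$, with $C$ then depending on $\delta>0$. Furthermore, as $k\to\infty$,
\begin{align}
R^*(k,n)&=\big(\tfrac14+o(1)\big)\,k^{-\Psi(\alpha)}&&\text{if }n=o(k\log k),\label{eq:sharp1}\\
R^*(k,n)&=(1+o(1))\,k^{-\Psi(\alpha)}&&\text{if $\alpha$ stays in a compact subset of }(\alpha_2,1).\label{eq:sharp2}
\end{align}
Finally, $R^*(k,n)\asymp\frac1k(1-\frac1k)^n$ for all $n\ge k\log k$.
\end{theorem}

The theorem distinguishes three regimes.
\begin{description}
\item[Bias regime] $\alpha\le\alpha_1$. The exponent is given by \eqref{eq:semi}. For $n=o(k\log^{1/3}k)$, formula \eqref{eq:sharp1} becomes
\[
R^*(k,n)=\big(\tfrac14+o(1)\big)\exp\Big(-4\sqrt{\tfrac{n\log k}{k}}\Big).
\]
\item[Transition regime] $\alpha_1<\alpha\le\alpha_2$. The exponent is given by \eqref{eq:Psi} and lies between $\alpha+0.85$ and $\alpha+1$. We do not have a closed form for it here, nor for $\alpha_2$, and we do not determine the logarithmic factor in \eqref{eq:main}.
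\item[Variance regime] $\alpha>\alpha_2$. The risk is of order $e^{-n/k}/k$, which is the normalized variance of the number of missed symbols. The count of observed symbols reaches this order only for $n\ge k\log k-O(k)$. Fewer samples suffice once its bias is removed.
\end{description}

The sample complexity is determined to first order at every accuracy.

\begin{theorem}\label{thm:sample}
Fix $c_0<\frac12$. As $k\to\infty$, uniformly in $\frac1k\le\epsilon\le c_0$,
\[
n^*(k,\epsilon)=(1+o(1))\,k\log k\cdot\Psi^{-1}\Big(\frac{2\log\frac1{2\epsilon}}{\log k}\Big).
\]
In particular,
\[
n^*(k,\epsilon)=(1+o(1))\begin{cases}\dfrac{k}{4\log k}\log^2\dfrac1{2\epsilon},&\epsilon=k^{-o(1)},\text{ including fixed }\epsilon,\\[8pt](2\gamma-1)\,k\log k,&\epsilon=k^{-\gamma},\ \frac23\le\gamma\le1.\end{cases}
\]
\end{theorem}

\subsection{Previous work}

Valiant and Valiant \cite{VV11} showed that $n^*\asymp k/\log k$ for small fixed $\epsilon$. Wu and Yang \cite{WY19} proved that $n^*\asymp\frac k{\log k}\log^2\frac1\epsilon$. For $\epsilon\to0$ with $\epsilon=k^{-o(1)}$, they placed the leading constant between $\frac1{2e^2}$ and $\frac1{2.494}$. To our knowledge these are the best previous constants. Theorem~\ref{thm:sample} shows that the true value is $\frac14$.

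For $\frac k{\log k}\ll n\ll k\log k$, the proofs in \cite{WY19} place $\log(1/R^*)$ between $3.158$ and $2\sqrt2e\approx7.69$ times $\sqrt{n\log k/k}$, and the true value is $4$. Theorem~1 of arXiv:1504.01227 displays half of these two constants, which are the values that its proofs give for $\sqrt{R^*}$. Read literally, the lower bound displayed there would conflict with \eqref{eq:sharp1}, since $\sqrt2e<4$.

Chien and Milenkovic \cite{CM19} optimized the coefficients of the estimator by a convex program, with numerical gains but no improved asymptotic constant. Polyanskiy and Wu \cite{PW19}, following Juditsky and Nemirovski \cite{JN09}, showed that two-point lower bounds are dual to the bias--variance tradeoff of linear estimators. They combined this with complex analysis to solve the distinct elements and species extrapolation problems up to logarithmic factors; see also \cite{Eri26}. Our Lemma~\ref{lmm:dual} is a version of their duality, arranged to lose no constant factor. The related testing problem was recently settled up to constants \cite{FH26,Wang26}.

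Obstacle problems are known to govern the growth of weighted spaces of entire functions \cite{Ber09,HM13}. Our estimators use a standard device from that subject, which is to cut off a local model and correct it by H\"ormander's estimate; see for example \cite{HW21}.

\subsection{Organization}

Section~\ref{sec:lb} explains the lower bound and Section~\ref{sec:ub} the estimators. The proofs are in Sections~\ref{sec:pflb} and~\ref{sec:pfub}. Appendix~\ref{app:dual} contains the duality argument. Appendix~\ref{app:obs} treats the obstacle problem and proves Proposition~\ref{prop:Psi}.

\subsection{Notations}

Throughout, $K=\log k$, $\beta=k^{-1/4}$ and $\poi(\lambda,j)=e^{-\lambda}\lambda^j/j!$. For a measure $\nu$ we write $\nu_j=\int\poi(\lambda,j)\,d\nu(\lambda)$. The letters $c,C$ denote positive constants, absolute unless stated otherwise. Square roots are principal, and integrals over $\C$ are with respect to area. Standard facts about subharmonic functions can be found in \cite{Ran95}.

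We have $Q_a(z)=q_a(|z|)-\Re z$, where $q_a(r)=\frac{r^2+a^2}{2a}$ for $r\le a$ and $q_a(r)=r$ for $r\ge a$. The function $q_a$ is $1$-Lipschitz, $q_a\ge a/2$, and $q_{sa}(sr)=sq_a(r)$. The function $Q_0(z)=|z|-\Re z=2(\Re\sqrt{-z})^2$ is subharmonic, and
\begin{equation}\label{eq:gauss}
\frac{|z-t|^2}t=2Q_0(z)+\frac{(|z|-t)^2}t .
\end{equation}
A subharmonic function $V$ on $\C$ is \emph{$(a,L)$-admissible} if $V\le L/2+Q_a$ on $\C$ and $V\le0$ on $[a,\infty)$. Let $\calE(a,L)$ be the supremum of $V(0)$ over such $V$. It is nondecreasing in both arguments, and rescaling gives $\calE(a,L)=\frac L2\Psi(a/L)$. Hence
\begin{equation}\label{eq:scale}
\calE(sa,s'L)\le ss'\,\calE(a,L),\qquad s,s'\ge1.
\end{equation}

\section{Minimax lower bound}\label{sec:lb}

Suppose that the symbol counts are independent Poisson variables, with means $\lambda_i\ge a$ satisfying $\sum\lambda_i=ak$. Consider the linear estimator
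\begin{equation}\label{eq:linear}
\sum_{j\ge1}(1-u_j)h_j ,
\end{equation}
and put $u_0=1$ and
\begin{equation}\label{eq:f}
f(\lambda)=\sum_{j\ge0}u_j\,\poi(\lambda,j),\qquad M_\lambda(f)=\sum_{j\ge0}|u_j|^2\,\poi(\lambda,j).
\end{equation}
The bias of \eqref{eq:linear} is $-\sum_if(\lambda_i)$ and its variance is at most $\sum_iM_{\lambda_i}(f)$. A small bias forces $f$ to be small on $[a,\infty)$. A small variance limits the growth of $f$ in the complex plane. These are the two constraints in \eqref{eq:Psi}, and they prevent $f(0)=1$ unless the error is large enough.

\begin{lemma}\label{lmm:linear}
Let $L>0$, $L'=L+2\log3$, $0<a\le T/4$ and $L'\le T/4$. Let $f$ be a finite sum \eqref{eq:f} with real coefficients and $u_0=1$. Suppose that
\[
|f(\lambda)|\le\epsilon\,\frac\lambda a,\qquad M_\lambda(f)\le\epsilon^2e^L\,\frac\lambda a\qquad\text{for all }\lambda\in[a,T].
\]
Then $\log\frac1{2\epsilon}\le\calE(a/\rho,L')$, where $\rho=1-L'/T$.
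\end{lemma}

Duality turns the absence of a good linear estimator into a pair of priors. It takes the place of exact moment matching, and yields a bound for all estimators.

\begin{prop}\label{prop:lb}
For $0<\eta\le\frac1{10}$ there is a constant $C_\eta$ such that the following holds for all large $k$ and all $k/K^2\le n\le kK$. Let $\alpha=\frac n{kK}$ and $\epsilon_0=\frac12\exp(-\frac12(K+C_\eta)\Psi(\alpha))$. Then
\[
R^*(k,n)\ge(1-6\eta)\max\{\epsilon_0^2,\ e^{-n/k}/k\}.
\]
If moreover $k\epsilon_0\ge k^\eta$, then $n^*(k,(1-3\eta)\epsilon_0)>n$.
\end{prop}

\section{Optimal estimator via entire functions}\label{sec:ub}

Every entire function $f$ with $f(0)=1$ has an expansion \eqref{eq:f}, with $u_j=(e^zf)^{(j)}(0)$, and so defines a linear estimator. The next lemma transfers it to a fixed sample size.

\begin{lemma}\label{lmm:reduce}
Let $k$ be large, $k/K^2\le n\le kK$ and $a=(1-\beta)n/k$. For entire $f$ with $f(0)=1$, put
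\[
b=\max_{a\le\lambda\le ak}\frac a\lambda|f(\lambda)|,\qquad v=\sup_{a\le\lambda\le ak}\frac a\lambda M_\lambda(f).
\]
There is an integer-valued estimator based on $n$ samples such that, for every $P\in\calD_k$, we have $\hat S-S=d+\zeta$ with $d$ deterministic, $|d|\le bk$ and $(\E\zeta^2)^{1/2}\le\sqrt{vk}+1+b$.
\end{lemma}

The monomials are orthogonal for the Gaussian weight, and $\int|z|^{2j}e^{-|z|^2/\lambda}=\pi\lambda^{j+1}j!$. Applied to $e^zf$, this gives the Fock space identity
\begin{equation}\label{eq:fock}
M_\lambda(f)=\frac1{\pi\lambda}\int|f(z)|^2e^{-|z-\lambda|^2/\lambda}.
\end{equation}

A simple explicit choice already attains the constant $4$. Take
\[
f(\lambda)=\frac{\cosh(\sigma\sqrt{a-\lambda})}{\cosh(\sigma\sqrt a)},
\]
a limit of rescaled Chebyshev polynomials. Then $b\le2e^{-\sigma\sqrt a}$. Also $|f(z)|\le2e^{\sigma\Re\sqrt{-z}}\le2e^{\sigma^2/8+Q_0(z)}$, so \eqref{eq:gauss} and \eqref{eq:fock} give $M_\lambda(f)\le Ce^{\sigma^2/4}\sqrt{1+\lambda}$. The choice $\sigma^2=4(1-\eta)K$ yields $R^*\le\exp(-(4-O(\eta))\sqrt{nK/k})$ for $k/K\ll n\ll kK$.

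For the full theorem we need functions whose modulus follows the solution of the obstacle problem. We write $f(\lambda)=F(\lambda/L)$ for a large parameter $L$, and define
\[
\|F\|_t^2=\frac L{\pi t}\int|F(z)|^2e^{-L|z-t|^2/t},
\]
so that $M_{Lt}(f)=\|F\|_t^2$.

\begin{prop}\label{prop:ub}
Let $L\to\infty$ and write $\Psi=\Psi(\alpha)$. In each case below there is an entire function $F$ with $F(0)=1$ that satisfies the stated bounds, uniformly in $\alpha$ and in $t\ge\alpha$.
\begin{enumerate}
\item[(a)] If $L^{-4}\le\alpha\le\alpha_1$, then
\[
|F(t)|\le\big(\tfrac12+C\alpha^2+o(1)\big)\frac t\alpha e^{-L\Psi/2},\qquad\|F\|_t^2\le C\alpha^{-3}e^{L-L\Psi}.
\]
\item[(b)] If $\alpha_1/2\le\alpha\le1$, then for $t\le e^L$,
\[
|F(t)|^2\le CL^9t^2e^{-L\Psi},\qquad\|F\|_t^2\le CL^6te^{L-L\Psi}.
\]
\item[(c)] If $\alpha_2+\delta\le\alpha\le1$ with $\delta>0$ fixed, then
\[
|F(t)|^2\le o(1)\,t^2e^{-L\Psi},\qquad\|F\|_t^2\le(1+o(1))e^{L-L\Psi}.
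\]
\end{enumerate}
\end{prop}

These functions come from an existence theorem, and we make no claim about running time.

\section{Proof of lower bounds}\label{sec:pflb}

\subsection{Proof of Proposition~\ref{prop:lb}}

Let $a=(1+5\beta)n/k$ and $T=K^3$. Call a finite measure $\pi$ on $[a,T]$ \emph{feasible} if
\[
(1-3\beta)a\le\int\lambda\,d\pi\le(1-\beta)a.
\]
We first reduce the problem to predicting one Poisson variable from others that are independent of it.

\begin{lemma}\label{lmm:ppp}
For every $n$-sample estimator $\hat S$ there is a randomized predictor $\hat h=\hat h(h_1,h_2,\dots)$ with the following property. If $\pi$ is feasible and $h_j\sim\Poi(k\pi_j)$, $j\ge0$, are independent, then uniformly in $\pi$, $\hat S$ and $x>0$,
\begin{align*}
\E(\hat h-h_0)^2&\le\sup_{P\in\calD_k}\E(\hat S-S)^2+o(1),\\
\Prob[|\hat h-h_0|\ge x]&\le\sup_{P\in\calD_k}\Prob[|\hat S-S|\ge x]+o(1).
\end{align*}
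\end{lemma}

The errors $o(1)$ are harmless, because $ke^{-n/k}\ge1$ and $k\epsilon_0\ge\frac12e^{-C_\eta}$.

\emph{One prior.} Take $\pi=(1-\beta)\delta_a$. Then $h_0$ is independent of $\hat h$ and has variance $(1-\beta)ke^{-a}=(1-o(1))ke^{-n/k}$. This proves $R^*\ge(1-o(1))e^{-n/k}/k$.

If $e^{-a}\ge k\epsilon_0^2$, the bound by $\epsilon_0^2$ follows as well. So does the last assertion: when the variance diverges, the central limit theorem shows that $h_0$ is at least one standard deviation away from any given point with probability at least $0.3$. From now on assume $e^{-a}<k\epsilon_0^2$.

\emph{Two priors.} Put $\vartheta=\eta^3/k$ and $L=K+\log(17/\eta^3)$. With $L'$ and $\rho$ as in Lemma~\ref{lmm:linear}, set $C_\eta=L'-K+1$. Suppose that some finite sum \eqref{eq:f} satisfies
\[
|f(\lambda)|\le\epsilon_0\frac\lambda a,\qquad\sum_{j\ge1}u_j^2\,\poi(\lambda,j)\le\frac{16\epsilon_0^2}\vartheta\frac\lambda a\qquad\text{on }[a,T].
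\]
Adding the term $j=0$ gives $M_\lambda(f)\le\epsilon_0^2e^L\lambda/a$. Lemma~\ref{lmm:linear} and \eqref{eq:scale} then give
\[
\log\frac1{2\epsilon_0}\le\calE(a/\rho,L')\le(1+O(K^{-2}))\frac{L'}2\Psi(\alpha)<\frac{K+C_\eta}2\Psi(\alpha),
\]
which contradicts the definition of $\epsilon_0$. Therefore Lemma~\ref{lmm:dual} in Appendix~\ref{app:dual} provides a signed measure $\nu$ and a positive measure $\sigma$ on $[a,T]$ with
\[
\int\lambda\,d|\nu|\le2a,\qquad\int\lambda\,d\sigma\le a,\qquad\nu_0=2\epsilon_0,\qquad\sum_{j\ge1}\frac{\nu_j^2}{\sigma_j}\le\frac{\eta^3}k .
\]
By Cauchy--Schwarz and $a\ge K^{-2}$,
\[
\Big|\int\lambda\,d\nu\Big|=\Big|\sum_{j\ge1}j\nu_j\Big|\le\Big(\frac1k\int(\lambda+\lambda^2)\,d\sigma\Big)^{1/2}\le\sqrt{\frac{(1+T)a}k}\le\beta a.
\]
Let $\nu^\pm$ be the positive and negative parts of $\nu$, and put
\[
\pi^\pm=(1-2\eta)\nu^\pm+\eta\sigma+s\delta_a.
\]
For $s=0$ the average of the two first moments is at most $(1-\eta)a$. Choose $s\ge0$ to make this average equal to $(1-2\beta)a$. Then both measures are feasible.

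The Kullback--Leibler divergence from $\Poi(x)$ to $\Poi(y)$ is at most $(x-y)^2/y$. So the divergence between the two laws of $(h_j)_{j\ge1}$ is at most $k\sum_{j\ge1}\nu_j^2/(\eta\sigma_j)\le\eta^2$. By Pinsker's inequality, the two laws of $\hat h$ have a common part of mass at least $1-\eta$.

The two means $\mu_\pm$ of $h_0$ differ by $2(1-2\eta)k\epsilon_0$. Since $(x-\mu_+)^2+(x-\mu_-)^2\ge\frac12(\mu_+-\mu_-)^2$ for all $x$, one of the two mean squared errors is at least $(1-\eta)(1-2\eta)^2k^2\epsilon_0^2$. This proves the risk bound.

A Poisson median lies within $1$ of the mean \cite{Choi94}. So for every $x$, under one of the two priors, $|h_0-x|\ge(1-2\eta)k\epsilon_0-1$ with probability at least $\frac12$. Hence one of the two error probabilities at this distance is at least $(1-\eta)/4>0.2$. This proves the last assertion. \qed

\subsection{Lower bound parts of Theorems~\ref{thm:main} and~\ref{thm:sample}}

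\begin{proof}[Proof of the lower bounds in Theorem~\ref{thm:main}]
Bounded values of $k$ only affect the constants. For $k/K^2\le n\le kK$, Proposition~\ref{prop:lb} gives \eqref{eq:main} because $\Psi(\alpha)\le2$. It gives \eqref{eq:sharp1} because $\Psi(\alpha)\to0$ and $\eta$ is arbitrary. It gives \eqref{eq:sharp2} through the term $e^{-n/k}/k$. For $n<k/K^2$ we have $k^{-\Psi(\alpha)}\to1$, and monotonicity in $n$ gives $R^*\ge\frac14-o(1)$.

Now let $n\ge kK$ and $\theta=(1-1/k)^n$, so that $k\theta\le1$. Compare the uniform distribution on $\{1,\dots,k\}$ with the uniform distribution on a random subset of size $k-1$. At any sample that misses a symbol, the likelihood ratio of the second model to the first is at least $1/(k\theta)\ge1$. Under the first model such samples have probability at least $k\theta-\binom k2\theta^2\ge k\theta/2$. Thus every estimator is wrong with probability at least $k\theta/4$ under one of the models, and $R^*\ge\theta/(4k)$. Finally, $\theta/k\asymp k^{-1-\alpha}$ for $n\le k^2$.
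\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:sample}]
Define $\alpha_0\le1$ by $\frac12k^{-\Psi(\alpha_0)/2}=\epsilon$. Fix a small $\delta>0$ and let $n=\lfloor(1-\delta)\alpha_0kK\rfloor$, which is at least $k/K^2$ for large $k$. After passing to a subsequence, $\alpha_0$ converges.

If the limit is positive, strict monotonicity of $\Psi$ gives $\epsilon_0\ge k^c\epsilon$, with $c$ depending on $\delta$. If the limit is zero, \eqref{eq:semi} gives $2\epsilon_0=(2\epsilon)^{\sqrt{1-\delta}+o(1)}$. Since $2\epsilon\le2c_0<1$, we get $\epsilon_0\ge(1+c)\epsilon$, with $c$ depending on $\delta$ and $c_0$. In both cases Proposition~\ref{prop:lb}, with $\eta$ small, gives $n^*(k,\epsilon)>n$.
\end{proof}

\subsection{Proof of lemmas}

\begin{proof}[Proof of Lemma~\ref{lmm:linear}]
For $|z|\le T$ take $\lambda=\max(a,|z|)$. By Cauchy--Schwarz,
\begin{equation}\label{eq:growth}
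|f(z)|\le M_\lambda(f)^{1/2}e^{|z-\lambda|^2/(2\lambda)}\le\epsilon\sqrt{\lambda/a}\;e^{L/2+Q_a(z)}.
\end{equation}
Let $G_1$ be the Green function of $\C\setminus[-1,1]$ with pole at infinity, extended by zero. It is continuous and subharmonic on $\C$. It satisfies $G_1(w)\le\log(1+2|w|)$, and $G_1(w)=\log|2w|+o(1)$ at infinity. Define
\[
G_2(z)=\log\frac{|\sqrt a+\sqrt{a-z}|^2}{|z|},\qquad U(z)=\max\Big\{0,\ G_1\Big(\frac{af(z)}{\epsilon z}\Big)-G_2(z)\Big\}.
\]
The function $G_2$ is harmonic off $\{0\}\cup[a,\infty)$ and vanishes on $[a,\infty)$. The singularities at $0$ cancel, and $U(0)=\max\{0,\log\frac1{2\epsilon}\}$. On $[a,T]$ the argument of $G_1$ lies in $[-1,1]$, so $U=0$ there. Hence $U$ is continuous and subharmonic in $|z|<T$.

Since $|\sqrt a+\sqrt{a-z}|^2\ge a+|a-z|\ge\lambda$, \eqref{eq:growth} gives
\[
U(z)\le\max\Big\{0,\log\frac{|z|+2a|f(z)|/\epsilon}\lambda\Big\}\le\frac{L'}2+Q_a(z).
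\]
It remains to extend $U$ to the plane. Let $\tilde U(z)=U(\rho z)-(1-\rho)\Re z$. Then $\tilde U\le0$ on $[a/\rho,T)$, and
\[
\tilde U(z)\le L'/2+\rho\,q_{a/\rho}(|z|)-\Re z .
\]
For $T/2\le|z|<T$ the right side equals $Q_0(z)+L'/2-L'|z|/T\le Q_0(z)$. So the function equal to $\max(\tilde U,Q_0)$ in $|z|<T$ and to $Q_0$ elsewhere is $(a/\rho,L')$-admissible. Its value at $0$ is at least $\log\frac1{2\epsilon}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lmm:ppp}]
We may assume $0\le\hat S\le k$. Let $(\lambda_i)$ be a Poisson process of intensity $k\pi$, and give each point an independent count $N_i\sim\Poi(\lambda_i)$. The numbers $h_j=\#\{i:N_i=j\}$ have the stated law, and the number of points is $S=\sum_{j\ge0}h_j$.

Put $\Lambda=\sum\lambda_i$ and $N=\sum N_i$. The mean of $\Lambda$ lies in $[(1+\beta)n,(1-\beta)ak]$, its variance is at most $Tak$, and each point is at most $T$. By Bernstein's inequality, the event $\mathcal G=\{\Lambda\le ak,\ N\ge n\}$ fails with probability at most $C\exp(-c\beta^2n/T)\le\exp(-k^{1/3})$.

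Given $(h_j)_{j\ge1}$, assign to the observed points distinct uniformly random labels from $\{1,\dots,k\}$. Put the $N$ observations in random order and apply $\hat S$ to the first $n$. Call the result $\tilde S$, and set $\tilde S=0$ if this procedure is impossible.

Condition on the points and on $\mathcal G$. The input to $\hat S$ is then an independent sample from a random relabelling of $(\lambda_i/\Lambda)$. This distribution belongs to $\calD_k$ and has support size $S$. Take $\hat h=\tilde S-\sum_{j\ge1}h_j$, so that $\hat h-h_0=\tilde S-S$. The complement of $\mathcal G$ contributes $o(1)$ by Cauchy--Schwarz, since $S$ is Poisson with mean at most $k$.
\end{proof}

\section{Proof of upper bounds}\label{sec:pfub}

\subsection{Proof of Proposition~\ref{prop:ub}}

We use H\"ormander's estimate \cite[Theorem 4.2.6]{Hor94}. If $\varphi$ is subharmonic on $\C$, $s>0$, and the right side below is finite, then there is a solution of $\bar\partial w=g$ with
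\begin{equation}\label{eq:hor}
s\int|w|^2e^{-2\varphi}(1+|z|^2)^{-s}\le\int|g|^2e^{-2\varphi}(1+|z|^2)^{2-s}.
\end{equation}
The next lemma converts such a bound into bounds on bias and variance.

\begin{lemma}\label{lmm:convert}
Let $0<\alpha\le1$, $L\ge1$ and $0<p\le2$. Suppose that $U\le\frac12+Q_\alpha+C/L$ on $\C$, and that $U\le C/L$ within distance $L^{-2}$ of $[\alpha,\infty)$. Put $I=\int|w|^2e^{-2LU}(1+|z|^2)^{-p}$. Then for $t\ge\alpha$,
\[
\|w\|_t^2\le CLe^LI\,\frac{(1+t)^{2p}}t,\qquad|w(t)|^2\le CL^4I\,(1+t)^{2p},
\]
where the second bound requires $w$ to be holomorphic in $|z-t|<L^{-2}$.
\end{lemma}

\begin{proof}[Proof of part (a)]
We use the explicit solution $V$ of the obstacle problem and the objects $Z,\Phi,D,\Omega,\phi_*,\delta_0$ from Lemma~\ref{lmm:explicit} in Appendix~\ref{app:obs}. Write $z=Z(\phi)$ and $\phi=\frac12+\xi+iy$.

\emph{The local model.} The quotient $(\alpha-Z(\phi))/\phi^2$ is bounded and has real part at least $\frac14$. Hence the functions
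\[
B(\phi)=\Big(1+\phi\sqrt{\frac{\alpha-Z(\phi)}{\alpha\phi^2}}\Big)^2,\qquad m(\phi)=(1-4\phi^2)e^{4\phi^2}
\]
are holomorphic for $|\Re\phi|<\frac12+\delta_0$. Define
\[
A=\tfrac12m(\phi)\big[B(\phi)e^{L\Phi(\phi)}+B(-\phi)e^{-L\Phi(\phi)}\big].
\]
This is even in $\phi$, so it is a holomorphic function of $z$. On the imaginary axis, $|B|=Z/\alpha$, $|m|\le1$ and $\Re\Phi=0$. Also $B(\phi_*)=4$ and $B(-\phi_*)=0$. Thus
\begin{equation}\label{eq:A}
|A|\le t/\alpha\ \text{ at }z=t\ge\alpha,\qquad A=2m(\phi_*)e^{L\Psi/2}\ \text{ at }z=0.
\end{equation}
Here $1/m(\phi_*)\le1+C\alpha^2$, since $\phi_*<\frac13$ and $\phi_*\le C\sqrt\alpha$. For $\Re\phi\ge0$ we have $\Re\Phi\ge0$, and therefore
\begin{equation}\label{eq:Abound}
|A|\le C\alpha^{-1}|\phi-\tfrac12|\,e^{-3y^2}e^{L\Re\Phi}.
\end{equation}

\emph{The correction.} Let $\chi$ be a smooth function of $|\Re\phi|$ with values in $[0,1]$, equal to $1$ up to $\frac12+\frac{\delta_0}3$ and to $0$ beyond $\frac12+\frac{2\delta_0}3$. Extend it by zero to the $z$-plane. The function $\bar\partial\chi$ is bounded, and on its support $V-|\Re\Phi|=D\ge c$. Apply \eqref{eq:hor} with $\varphi=LV$, $s=\frac12$ and $g=A\bar\partial\chi$. By \eqref{eq:Abound} and $\alpha\ge L^{-4}$, the solution satisfies
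\[
\int|w|^2e^{-2LV}(1+|z|^2)^{-1/2}\le e^{-cL}.
\]
The function $\chi A-w$ is entire, and $w$ is holomorphic in $\Omega$. By Lemma~\ref{lmm:explicit}(iii), Lemma~\ref{lmm:convert} applies with $U=V$. It gives $|w(t)|=o(t/\alpha)$ and $\|w\|_t^2=o(e^L)$. The mean value inequality on $|z|<L^{-2}$, where $V\le V(0)+C/L$, gives $|w(0)|=o(e^{L\Psi/2})$.

Let $F$ be $\chi A-w$ divided by its value at $0$. The bound on $|F(t)|$ follows from \eqref{eq:A}.

\emph{The variance.} It remains to prove $\|\chi A\|_t^2\le C\alpha^{-3}e^L$. We change variables to $\phi$ with $\Re\phi>0$. Using \eqref{eq:gauss}, \eqref{eq:Abound}, $D\ge c\xi^2$ and $|Z'|^2\le C(1+y^2)$, we obtain
\[
\|\chi A\|_t^2\le\frac{CLe^L}{\alpha^2t}\iint(\xi^2+y^2)e^{-5y^2}\exp\Big(-cL\xi^2-\frac{L(|Z|-t)^2}t\Big)\,d\xi\,dy.
\]
The term $\xi^2$ contributes at most $CL^{-3/2}$ to the integral. For the term $y^2$, let
\[
\ell(y)=|Z(\tfrac12+iy)|=(\tfrac14+y^2)\Big(1-\frac{\pi^2\alpha}{\cosh^2\pi y}\Big),\qquad X=\frac{(\ell(y)-t)^2}{1+t}.
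\]
The function $\ell$ is even, and $\ell'(y)\ge y/2$ for $y\ge0$. Since $\big||Z|-\ell(y)\big|\le C|\xi|(1+|y|)$, we have
\[
\frac X{1+y^2}\le\frac{2(|Z|-t)^2}t+C\xi^2.
\]
So the exponential in the integral is at most $Ce^{-c'L\xi^2}(1+y^2)/(1+LX)$ for some $c'>0$. Moreover $y^2(1+y^2)e^{-5y^2}\,dy\le C\,d\ell$ for $y\ge0$. The term $y^2$ therefore contributes at most
\[
CL^{-1/2}\int_{\mathbb R}\frac{d\ell}{1+L(\ell-t)^2/(1+t)}\le\frac{C\sqrt{1+t}}L.
\]
Since $\sqrt{1+t}/t\le C/\alpha$, the claim follows.
\end{proof}

\begin{proof}[Proof of part (b)]
Let $V$ attain the supremum in \eqref{eq:Psi}, which is possible by Lemma~\ref{lmm:holder}. Put $r=L^{-2}$ and $U(z)=\max_{|h|\le r}V(z+h)$. This function is subharmonic, and $U\ge\Psi/2$ on $|z|\le r$. It satisfies the hypotheses of Lemma~\ref{lmm:convert}, by Lemma~\ref{lmm:holder} and because $Q_\alpha$ is $2$-Lipschitz.

Let $\chi$ be a smooth cutoff equal to $1$ on $|z|\le r/2$, supported in $|z|<r$, with $|\bar\partial\chi|\le C/r$. Apply \eqref{eq:hor} with $\varphi=LU+\log|z|$, $s=1/L$ and $g=\bar\partial\chi$. This gives
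\[
\int|w|^2|z|^{-2}e^{-2LU}(1+|z|^2)^{-1/L}\le CL^5e^{-L\Psi}.
\]
Near $0$ the function $w$ is holomorphic and $U$ is bounded above, so $w(0)=0$. Hence $F=\chi-w$ is entire and $F(0)=1$. Apply Lemma~\ref{lmm:convert} to $F$, with $p=1+1/L$ and $I\le CL^5e^{-L\Psi}$. The result follows because $(1+t)^{2p}\le Ct^2$ in the stated range.
\end{proof}

\begin{proof}[Proof of part (c)]
Constants here may depend on $\delta$. Let $V$ attain the supremum in \eqref{eq:Psi} at $\alpha_2$, so that $V(0)=(1+\alpha_2)/2$. Put $\rho=\alpha_2/\alpha\le1-\delta$ and
\[
W(z)=V(\rho z)+\rho\Re z-V(0).
\]
Then $W(0)=0$ and $W(z)\le\rho\,(q_\alpha(|z|)-\alpha/2)\le|z|^2/(2\alpha)$. For a small constant $r>0$ define
\[
U(z)=\frac{1+\alpha}2-\Re z+\max_{|h|\le r}\Big\{W(z-h)+\frac{|z|^2-|z-h|^2}{2\alpha}\Big\}.
\]
This is subharmonic, since $|z|^2-|z-h|^2$ is affine in $z$.

For $|z|\le\alpha$ the maximum is at most $|z|^2/(2\alpha)$, with equality when $|z|\le r$, by taking $h=z$. For $|z|\ge\alpha$ it is at most $\rho(|z|-\alpha/2+r)+r|z|/\alpha\le|z|-\alpha/2$. Thus $U\le\frac12+Q_\alpha$, with equality on $|z|\le r$. Within distance $r$ of a point $t\ge\alpha$, Lemma~\ref{lmm:holder} gives
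\[
U\le(1-\rho)(\alpha/2-t)+C\sqrt r\,(1+t)\le0.
\]

Let $A=e^{-Lz}$, and let $\chi$ be a cutoff as in part (b) for this $r$, with values in $[0,1]$. On $|z|\le r$ we have $|A|^2e^{-2LU}=e^{-L\Psi-L|z|^2/\alpha}$. So \eqref{eq:hor}, with $\varphi=LU$, $s=\frac12$ and $g=A\bar\partial\chi$, gives a solution with
\[
\int|w|^2e^{-2LU}(1+|z|^2)^{-1/2}\le e^{-L\Psi-cL}.
\]
The mean value inequality on $|z|<1/L$ gives $w(0)=o(1)$. Lemma~\ref{lmm:convert} gives $|w(t)|^2=o(t^2e^{-L\Psi})$ and $\|w\|_t^2=o(e^{L-L\Psi})$. Finally, $\chi(t)=0$ for $t\ge\alpha$, and
\[
\|\chi A\|_t^2\le\|A\|_t^2=e^{-Lt}\le e^{L-L\Psi}.
\]
Take $F$ to be $\chi A-w$ divided by its value at $0$.
\end{proof}

\subsection{Upper bound parts of Theorems~\ref{thm:main} and~\ref{thm:sample}}

\begin{proof}[Proof of the upper bounds in Theorem~\ref{thm:main}]
For $n<k/K^2$, the constant estimator $\lfloor k/2\rfloor$ has risk $\frac14+o(1)$. For $n\ge kK$, the number of observed symbols has mean squared error at most $k\theta+k^2\theta^2\le2k\theta$, where $\theta=(1-1/k)^n$.

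In the remaining range let $a=(1-\beta)n/k$. We apply Proposition~\ref{prop:ub} at $\alpha'=a/L$, and then Lemma~\ref{lmm:reduce} to $f(\lambda)=F(\lambda/L)$. For $L\le K$, \eqref{eq:scale} gives
\begin{equation}\label{eq:loss}
L\Psi(\alpha')\ge K\Psi(\alpha)-(K-L+\beta K)\Psi(\alpha).
\end{equation}

If $\alpha\le\alpha_1/2$, take $L=K-4\log(1/\alpha)$. Since $\alpha\ge K^{-3}$, we have $L\sim K$, so part (a) applies. The loss in \eqref{eq:loss} is $O(\sqrt\alpha\log\frac1\alpha)+o(1)$. Hence
\begin{equation}\label{eq:bv}
b\le\Big(\tfrac12+O\big(\sqrt\alpha\log\tfrac1\alpha\big)+o(1)\Big)k^{-\Psi(\alpha)/2},\qquad v/k\le C\alpha\,k^{-\Psi(\alpha)}.
\end{equation}
This proves \eqref{eq:sharp1}, and \eqref{eq:main} without the logarithmic factor.

If $\alpha>\alpha_1/2$, take $L=K$, so that the loss in \eqref{eq:loss} is $o(1)$. Part (a) covers $\alpha\le\alpha_1$, part (b) gives \eqref{eq:main} for $\alpha>\alpha_1$, and part (c) gives the claims for $\alpha\ge\alpha_2+\delta$. The term $1+b$ in Lemma~\ref{lmm:reduce} is $O(k^{1-\Psi(\alpha)/2})$, and it is of smaller order when $\alpha$ stays away from $1$.
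\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:sample}]
Define $\alpha_0$ as before and let $n=\lceil(1+\delta)\alpha_0kK\rceil$. If $\alpha_0$ has a positive limit, then \eqref{eq:main} gives $R^*=o(\epsilon^2)$, and Markov's inequality applies. If $\alpha_0\to0$, then
\[
\tfrac12k^{-\Psi(\alpha)/2}=\tfrac12(2\epsilon)^{\sqrt{1+\delta}+o(1)}\le(1-c)\epsilon .
\]
By \eqref{eq:bv}, the estimator of Lemma~\ref{lmm:reduce} has $|d|\le(1-c+o(1))\epsilon k$ and $\E\zeta^2=o(\epsilon^2k^2)$. Its error probability therefore tends to zero.
\end{proof}

\subsection{Proof of lemmas}

\begin{proof}[Proof of Lemma~\ref{lmm:reduce}]
Replace each $u_j$ by its real part, which increases neither $b$ nor $v$. With $N\sim\Poi(ak)$ samples, the counts $N_i$ are independent with means $\lambda_i=akp_i$. The estimator $S_1$ given by \eqref{eq:linear} satisfies $S_1-S=-\sum_{i:p_i>0}u_{N_i}$. Since $\sum\lambda_i/a=k$, its bias $d$ has $|d|\le bk$, and its variance is at most $vk$.

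Let $S_2=S_1\mathbf 1_{\{N\le n\}}$, which can be simulated from $n$ samples. The Chernoff bound gives $\Prob[N>n]\le e^{-\beta^2n/2}$, so
\[
\E(S_2-S-d)^2\le vk+k^2(1+b)^2e^{-\beta^2n/2}.
\]
Averaging over $N$ removes the randomization and does not increase the left side. Rounding to an integer changes the estimator by at most $\frac12$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lmm:convert}]
The second bound is the mean value inequality for $|w|^2$. For the first, note that $\exp(2LQ_\alpha(z)-L|z-t|^2/t)$ is at most $1$ everywhere. By \eqref{eq:gauss} it equals $e^{-L(|z|-t)^2/t}$ for $|z|\ge\alpha$. Its product with $(1+|z|^2)^p$ is therefore at most $C(1+t)^{2p}$.
\end{proof}

\appendix

\section{Dual program}\label{app:dual}

\begin{lemma}\label{lmm:dual}
Let $0<a<T$ and $\epsilon,\vartheta>0$. Suppose that no finite sum \eqref{eq:f} with real coefficients and $u_0=1$ satisfies both
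\[
b(u):=\max_{a\le\lambda\le T}\frac a\lambda|f(\lambda)|\le\epsilon,\qquad v(u):=\max_{a\le\lambda\le T}\frac a\lambda\sum_{j\ge1}u_j^2\,\poi(\lambda,j)\le\frac{16\epsilon^2}\vartheta.
\]
Then there are a signed measure $\nu$ and a positive measure $\sigma$ on $[a,T]$ such that
\[
\int\lambda\,d|\nu|\le2a,\qquad\int\lambda\,d\sigma\le a,\qquad\nu_0=2\epsilon,\qquad\sum_{j\ge1}\frac{\nu_j^2}{\sigma_j}\le\vartheta.
\]
\end{lemma}

\begin{proof}
Let $\tau=\vartheta/(8\epsilon)$. The pairs $(\nu,\sigma)$ obeying the first two constraints form a convex, weak-$*$ compact set. The function
\[
J(u;\nu,\sigma)=\nu_0+\sum_{j\ge1}(u_j\nu_j+\tau u_j^2\sigma_j)
\]
is convex in the finitely supported sequence $u$, and it is affine and continuous in $(\nu,\sigma)$. Its maximum over $(\nu,\sigma)$ is $2b(u)+\tau v(u)$, which is at least $2\epsilon$ by hypothesis. By the minimax theorem \cite{Sion58}, some pair satisfies
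\[
2\epsilon\le\inf_uJ(u;\nu,\sigma)=\nu_0-\frac1{4\tau}\sum_{j\ge1}\frac{\nu_j^2}{\sigma_j}.
\]
Multiply $\nu$ by $s=2\epsilon/\nu_0\le1$. The sum becomes at most $4\tau s^2\nu_0=8\tau\epsilon s\le\vartheta$.
\end{proof}

\section{The obstacle problem}\label{app:obs}

In this appendix, admissible means $(\alpha,1)$-admissible.

\begin{lemma}\label{lmm:holder}
Every admissible $V$ satisfies $V(z)\le C|z-t|^{1/2}$ for $t\ge\alpha$ and $|z-t|\le1$. The supremum in \eqref{eq:Psi} is attained.
\end{lemma}

\begin{proof}
On the disc $|z-t|\le1$ we have $V\le\frac52$, and $V\le0$ on the radius $[t,t+1]$. In the slit disc, the harmonic measure of the circle is at most $\frac4\pi\arctan|z-t|^{1/2}$. This gives the first claim. The upper semicontinuous regularization of the supremum of all admissible functions is subharmonic. It inherits this bound and the bound $\frac12+Q_\alpha$, so it is admissible.
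\end{proof}

For $0<\alpha\le\alpha_1$ the problem can be solved explicitly. For $|\Re\phi|<1$ define
\[
Z(\phi)=\frac{\pi^2\alpha\phi^2}{\sin^2\pi\phi}-\phi^2,\qquad\Phi(\phi)=\phi+\pi\alpha\cot\pi\phi-\frac{Z(\phi)}\phi,\qquad D=\tfrac12+Q_0(Z)-\Re\Phi.
\]
Both $Z$ and $\Phi$ are holomorphic, with $Z$ even and $\Phi$ odd. Let $\phi_*=\frac1\pi\arcsin(\pi\sqrt\alpha)<\frac13$, so that $Z(\phi_*)=0$. Let $\Omega=Z(\{|\Re\phi|<\frac12\})$.

\begin{lemma}\label{lmm:explicit}
There is an absolute constant $\delta_0>0$ such that the following hold for $0<\alpha\le\alpha_1$.
\begin{enumerate}
\item[(i)] On $|\Re\phi|\le\frac12+\delta_0$, the difference quotients of $Z$ with respect to $\phi^2$ are bounded and have real part at most $-\frac14$. In particular, $\phi^2\mapsto Z$ is conformal and bi-Lipschitz. The imaginary axis is mapped onto $[\alpha,\infty)$.
\item[(ii)] For $0\le\Re\phi\le\frac12+\delta_0$ we have $\Re\Phi\ge0$ and $D\ge c(\Re\phi-\frac12)^2$.
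\item[(iii)] Let $V=|\Re\Phi|$ on $\Omega$ and $V=\frac12+Q_0$ elsewhere. Then $V$ is admissible and $\Psi(\alpha)=2V(0)=2\Phi(\phi_*)$. The set $\Omega$ contains a $c$-neighborhood of $\{0\}\cup[\alpha,\infty)$, and $|V(z)-V(z')|\le C|z-z'|^{1/2}$ on $\Omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) With $\omega=\phi^2$,
\[
\frac{dZ}{d\omega}=-1+\pi^2\alpha\,\frac{1-\pi\phi\cot\pi\phi}{\sin^2\pi\phi}.
\]
The fraction is holomorphic for $|\Re\phi|<1$ and tends to zero at infinity. At $\phi=\pm\frac12+iy$ its real part is $(1-\pi y\tanh\pi y)/\cosh^2\pi y\le1$. Since $1-\pi^2\alpha_1>0.28$, the maximum principle and uniform continuity give $\Re\frac{dZ}{d\omega}\le-\frac14$ on a slightly wider strip. The image of this strip in the $\omega$-plane is bounded by a parabola and is convex, so we may integrate along segments. Finally, $Z(iy)$ is real and increases from $\alpha$ to $\infty$ with $|y|$.

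(ii) Differentiation gives $\Phi'=-Z'/\phi=-2\,dZ/d\omega$, which is bounded and has positive real part. Since $\Phi$ is imaginary on the imaginary axis, $\Re\Phi\ge0$ to the right of it. In terms of $z=Z(\phi)$ we have $d\Phi/dz=-1/\phi$, and so
\begin{equation}\label{eq:grad}
2\partial_zD=\frac{\bar z}{|z|}-\Big(1-\frac1\phi\Big).
\end{equation}

On the line $\phi=\frac12+iy$ we have $Z=-\kappa\phi^2$, with $\kappa=1-\pi^2\alpha/\cosh^2\pi y\in[\frac14,1]$, and $\cot\pi\phi$ is imaginary. Hence $\Re\Phi=\frac12+\frac\kappa2$, $Q_0(Z)=\frac\kappa2$, and $\bar z/|z|=-\bar\phi/\phi=1-1/\phi$. Thus $D$ and its gradient vanish on this line. Its second normal derivative there equals its Laplacian in $\phi$, which is $|Z'|^2/|Z|\ge\frac14$.

Near the line, and also for large $|y|$, we have
\[
Q_0(Z)=2\Big(\Re\Big[\phi\sqrt{1-\pi^2\alpha/\sin^2\pi\phi}\,\Big]\Big)^2.
\]
This shows that $D$ has uniformly bounded third derivatives near the line. After decreasing $\delta_0$, the claimed bound therefore holds for $|\Re\phi-\frac12|\le\delta_0$. It also shows that $D\to2(\Re\phi-\frac12)^2$ uniformly as $|y|\to\infty$.

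For $0<\Re\phi<\frac12$ we have $|1-1/\phi|>1$. Now $D=\frac12+|z|-\Re(z+\Phi)$, where $|z|$ is $1$-Lipschitz and the last term has gradient of length $|1-1/\phi|$. So $D$ has no local minimum in this strip. On the imaginary axis $D=\frac12$. The minimum principle on $0\le\Re\phi\le\frac12-\delta_0$ now gives $D\ge c$ there.

(iii) The function $V$ is continuous and nonnegative, and it vanishes on $[\alpha,\infty)$. It is harmonic on the rest of $\Omega$ and subharmonic outside $\overline\Omega$. It is $C^1$ across the analytic curve $\partial\Omega$, where $D$ and \eqref{eq:grad} vanish. Hence $V$ is subharmonic, and by (ii) it is admissible.

On $\partial\Omega$ we have $|z|\ge(1-\pi^2\alpha)/4\ge\alpha$; the last inequality is exactly the condition $\alpha\le\alpha_1$. So $V=\frac12+Q_\alpha$ on $\partial\Omega$. Let $U$ be any admissible function. Then $U-V$ is subharmonic on $\Omega\setminus[\alpha,\infty)$ and nonpositive at its finite boundary points. It is bounded above, because $Q_\alpha$ is bounded on $\Omega$. The extended maximum principle gives $U(0)\le V(0)$.

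By (i), $\min_\pm|\phi\pm\phi'|\le2|Z(\phi)-Z(\phi')|^{1/2}$. The last two claims follow, since $\phi_*<\frac13$ and $\Phi$ is odd and Lipschitz.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:Psi}]
Continuity follows from \eqref{eq:scale} and monotonicity. For $\alpha\le\alpha_1$, Lemma~\ref{lmm:explicit} gives
\[
\Psi(\alpha)=\frac2\pi\arcsin(\pi\sqrt\alpha)+2\sqrt{\alpha(1-\pi^2\alpha)},
\]
which is \eqref{eq:semi}. In particular $\Psi(\alpha_1)-\alpha_1=0.855\ldots<1$. For every $\alpha$, evaluating the obstacle at $0$ gives $\Psi(\alpha)\le1+\alpha$.

Let $V$ be admissible, $\alpha'>\alpha$ and $\rho=\alpha/\alpha'$. The function
\[
V(\rho z)-(1-\rho)\Re z+\tfrac12(\alpha'-\alpha)
\]
is $(\alpha',1)$-admissible, because $q_\alpha(\rho r)=\rho q_{\alpha'}(r)$ and $q_{\alpha'}\ge\alpha'/2$. Hence $\Psi(\alpha)-\alpha$ is nondecreasing.

It remains to show that $\Psi(\frac13)\ge\frac43$. For this it suffices that $2\Re\sqrt{1-z}$ be $(1,3)$-admissible. Write $\sqrt{1-z}=x+iy$ and $t=1+s$ with $s\ge0$. Then
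\[
|z-t|^2=(s-x^2-y^2)^2+4sx^2.
\]
If $s\le x^2$, then $|z-t|^2/t\ge(s+x^2)^2/t\ge2(s+x^2)-t\ge2x^2-1$. If $s\ge x^2$, then $|z-t|^2/t\ge4x^4/(1+x^2)\ge2x^2-1$. Since $2x^2-1\ge4x-3$, we obtain $2x\le\frac32+Q_1(z)$, as required.
\end{proof}

\begin{thebibliography}{RRSS09}
\bibitem[Ber09]{Ber09} R.~Berman. Bergman kernels for weighted polynomials and weighted equilibrium measures of $\C^n$. \emph{Indiana Univ. Math. J.} 58, 2009.
\bibitem[Cho94]{Choi94} K.~P.~Choi. On the medians of gamma distributions and an equation of Ramanujan. \emph{Proc. Amer. Math. Soc.} 121, 1994.
\bibitem[CM19]{CM19} I~Chien and O.~Milenkovic. Regularized weighted Chebyshev approximations for support estimation. arXiv:1901.07506.
\bibitem[Eri26]{Eri26} E.~Eriksson. The unseen species problem revisited. arXiv:2602.08769.
\bibitem[FH26]{FH26} R.~Ferreira Pinto Jr. and N.~Harms. Testing support size more efficiently than learning histograms. \emph{TheoretiCS}, 2026.
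\bibitem[HM13]{HM13} H.~Hedenmalm and N.~Makarov. Coulomb gas ensembles and Laplacian growth. \emph{Proc. London Math. Soc.} 106, 2013.
\bibitem[HW21]{HW21} H.~Hedenmalm and A.~Wennman. Planar orthogonal polynomials and boundary universality in the random normal matrix model. \emph{Acta Math.} 227, 2021.
\bibitem[H\"or94]{Hor94} L.~H\"ormander. \emph{Notions of Convexity}. Birkh\"auser, 1994.
\bibitem[JN09]{JN09} A.~Juditsky and A.~Nemirovski. Nonparametric estimation by convex programming. \emph{Ann. Statist.} 37, 2009.
\bibitem[PW19]{PW19} Y.~Polyanskiy and Y.~Wu. Dualizing Le Cam's method for functional estimation, with applications to estimating the unseens. arXiv:1902.05616.
\bibitem[Ran95]{Ran95} T.~Ransford. \emph{Potential Theory in the Complex Plane}. Cambridge University Press, 1995.
\bibitem[RRSS09]{RRSS09} S.~Raskhodnikova, D.~Ron, A.~Shpilka and A.~Smith. Strong lower bounds for approximating distribution support size and the distinct elements problem. \emph{SIAM J. Comput.} 39, 2009.
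\bibitem[Sio58]{Sion58} M.~Sion. On general minimax theorems. \emph{Pacific J. Math.} 8, 1958.
\bibitem[VV11]{VV11} G.~Valiant and P.~Valiant. Estimating the unseen: an $n/\log(n)$-sample estimator for entropy and support size, shown optimal via new CLTs. \emph{STOC}, 2011.
\bibitem[Wan26]{Wang26} Q.~Wang. Optimal support size testing. arXiv:2610.18723.
\bibitem[WY19]{WY19} Y.~Wu and P.~Yang. Chebyshev polynomials, moment matching, and optimal estimation of the unseen. \emph{Ann. Statist.} 47(2):857--883, 2019. arXiv:1504.01227.
\end{thebibliography}

\end{document}
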